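\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}^2}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{On the regularity of optimal conductors with insulating voids in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the conductors that minimize the sum of compliance, perimeter and volume when the surrounding void is perfectly insulating. Chambolle and Larsen proved that their free boundary is smooth in the plane. We prove that in three dimensions it is smooth outside a closed set which has zero volume and carries no perimeter. No geometric constraint is imposed on the admissible shapes. Filling the void with a fictitious material gives a bounded potential, and we use this bound to exclude thin wires near almost every boundary point.
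\end{abstract}

\section{Introduction}

In this paper we study the optimal shape of a conductor $E$, contained in a domain $\Omega\subset\R^3$, whose potential solves
\begin{equation}\label{state}
\left\{
\begin{aligned}
-\Delta u&=f &&\text{in } E,\\
\frac{\partial u}{\partial \mathbf n}&=0 &&\text{on }\partial E.
\end{aligned}
\right.
\end{equation}
The source $f$ acts in a fixed part of $E$, and the void $\Omega\setminus E$ is a perfect insulator. The performance of the conductor is measured by its compliance $\CC(E)=\int_E fu$, that is, by the dissipated power. We consider the minimizers of
\begin{equation}\label{Jintro}
J(E)=\CC(E)+\alpha\Per(E)+\lambda|E|,\qquad \alpha>0,\quad\lambda\ge0 .
\end{equation}
This is the scalar model problem of topology optimization. The perimeter term is there to prevent microstructures, and the basic question is whether it really produces shapes with a smooth boundary.

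In two dimensions the answer was given by Chambolle and Larsen \cite{CL}, who proved that the free boundary is of class $C^\infty$. In higher dimensions there is a regularity theory for two related families of problems. In the first one the void is replaced by a second material of positive conductivity. Partial regularity of the interface goes back to Ambrosio and Buttazzo \cite{AB} and Lin \cite{L}, and was refined in \cite{DF,FJ}; functionals of compliance type are treated by Arroyo-Rabasa \cite{AR}. These results need uniform ellipticity. In the second family the free boundary carries a Dirichlet condition, so that the potential can be extended by zero; see \cite{DV,DLPV}. For the insulating condition in \eqref{state} we are not aware of any regularity result in dimension three.

The new difficulty in three dimensions is that a current $\Phi$ can be carried by a thin wire at a cost of order $\Phi^{2/3}$ per unit length. Straight wires of arbitrarily small radius are in fact local minimizers (Remark \ref{wire}). Hence the uniform lower density estimate, on which the usual approach rests, is false. Closeness to a half-space in measure does not, by itself, exclude that wires are attached to the boundary or pass near it.

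Our starting point is the method used by Beretta, Cerutti, Pierotti and Ratti \cite{BCPR} for the reconstruction of planar cavities. Following Bourdin and Chambolle \cite{BC}, they give the cavity a small conductivity $\delta$ and recover the insulating problem as a $\Gamma$-limit. The passage to the limit uses an $L^\infty$ bound and a Caccioppoli inequality which do not depend on $\delta$. In \cite{BCPR} the cavities are assumed to be uniformly Lipschitz. Here we observe that both estimates survive for arbitrary shapes, and we use them to prove regularity.

Our main result, Theorem \ref{main}, concerns every minimizer of \eqref{Jintro}. It states that the free boundary is a $C^\infty$ surface near $\HH$-almost every point of the reduced boundary. Thus the smooth part is open and dense in the free boundary and accounts for all of its perimeter. The rest has zero volume.

The idea of the proof is the following. A wire which crosses a cube of side $r$ with a potential drop $\eta$ has radius about $r^2/\eta^2$, and so perimeter about $r^3/\eta^2$. Since $u$ is bounded, its supremum on concentric cubes has a limit as $r\to0$. For a wire along which this supremum is attained, $\eta$ therefore tends to zero, and the perimeter is much larger than $r^3$. On the other hand we show that, at almost every boundary point and along a sequence of scales, removing material from the cube saves at most $Cr^3$ of perimeter. The two facts are incompatible.

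Several tools come from earlier work. The one-sided curvature information obtained by adding material is the starting point of \cite{CL} and \cite{DV}. To remove material we use Smirnov's decomposition of a flux into curves \cite{S} and a thickened version of the dyadic irrigation tree of Xia \cite{X}. Branching constructions for energies similar to \eqref{Jintro} appear in \cite{CKO,KW}. The argument on wires is made rigorous by an iteration in the style of De Giorgi, and the last step relies on Tamanini's theory of almost minimal boundaries \cite{T}.

The paper is organized as follows. Section \ref{sec:notation} contains the assumptions and the two main theorems that we quote. In Section \ref{sec:direct} we construct the potential and derive the basic estimates. Section \ref{sec:reg} is devoted to the regularity of the free boundary, and Section \ref{sec:final} lists what our result leaves open. The most technical proof is given in the Appendix.

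\section{Notation and main assumptions}\label{sec:notation}

We denote by $B_r(x)$ the open ball and by $Q_r(x)=x+(-r,r)^3$ the open cube, omitting the center when it is the origin. The perimeter of $E$ in an open set $W$ is $\Per(E;W)$, and $\Per(E)=\Per(E;\Omega)$. The reduced boundary is $\partial^*E$. We also set
\[
\Per_\lambda(E;W)=\Per(E;W)+\lambda|E\cap W| .
\]
Standard facts on sets of finite perimeter can be found in \cite{EG,M}.

\begin{assumption}\label{as:1}
$\Omega\subset\R^3$ is a bounded connected Lipschitz domain and $\Omega_0\subset\Omega$ is open. The admissible conductors are all measurable sets $E$ with $\Omega_0\subset E\subset\Omega$.
\end{assumption}

\begin{assumption}\label{as:2}
The source $f\in L^\infty(\Omega)$ has zero mean and compact support in $\Omega_0$.
\end{assumption}

We call $U=\Omega\setminus\overline{\Omega_0}$ the design region and $\partial E\cap U$ the free boundary. The compliance of an admissible set is
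\begin{equation}\label{compl}
\CC(E)=\sup_{v\in H^1(\Omega)}\Big\{2\int_\Omega fv-\int_E|\nabla v|^2\Big\}\in[0,+\infty].
\end{equation}
If $E$ is a Lipschitz domain, every function in $H^1(E)$ extends to $\Omega$, so \eqref{compl} is the compliance of \eqref{state}. Replacing $f$ by $f/\sqrt\alpha$ and $\lambda$ by $\lambda/\alpha$, we assume in all proofs that $\alpha=1$.

A \emph{flux for $E$} is a field $\tau\in L^2(\Omega;\R^3)$ which vanishes a.e.\ outside $E$ and satisfies $\int_\Omega\tau\cdot\nabla v=\int_\Omega fv$ for all $v\in H^1(\Omega)$. By Young's inequality,
\begin{equation}\label{dual}
\CC(E)\le\int_\Omega|\tau|^2\qquad\text{for every flux $\tau$ for $E$.}
\end{equation}

For an oriented simple rectifiable curve $\gamma$ from $a$ to $b$, let $[\gamma]$ be the vector measure of integration along $\gamma$. Its divergence is the Dirac mass at $a$ minus the Dirac mass at $b$. We will use the following part of \cite[Theorem C]{S}.

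\begin{theorem}[Smirnov]\label{smirnov}
Let $N$ be a finite vector measure in $\R^3$ whose divergence is a finite measure. There is a finite positive measure $\pi$ on oriented simple rectifiable curves such that $\int|[\gamma]|\,d\pi\le|N|$ as measures, and such that $(\dv N)^+$ and $(\dv N)^-$ are the images of $\pi$ under the initial point map and the end point map.
\end{theorem}

We also recall the three-dimensional case of the main theorem of \cite{T}.

\begin{theorem}[Tamanini]\label{tamanini}
Let $E$ have locally finite perimeter in an open set $W\subset\R^3$, and let $0<\gamma<1/2$. Assume that, for all balls $B_s(y)\Subset W$ of radius less than a fixed constant,
\[
\Per(E;B_s(y))\le\Per(F;B_s(y))+Cs^{2+2\gamma}\qquad\text{whenever }E\triangle F\Subset B_s(y).
\]
Then $E$ agrees a.e.\ in $W$ with an open set of class $C^{1,\gamma}$.
\end{theorem}

In particular, local minimizers of the perimeter in $\R^3$ are of class $C^{1,\gamma}$, and hence smooth.

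\section{Analysis of the direct problem}\label{sec:direct}

\subsection{Filling the void with a fictitious material}

For $0<\delta<1$ set $a_\delta=\delta+(1-\delta)\chi_E$. Define $\CC_\delta(E)$ by replacing $\int_E|\nabla v|^2$ with $\int_\Omega a_\delta|\nabla v|^2$ in \eqref{compl}, and let $J_\delta$ be the corresponding functional. The supremum is attained at the solution $u_\delta\in H^1(\Omega)$, with zero mean, of
\begin{equation}\label{udelta}
\int_\Omega a_\delta\nabla u_\delta\cdot\nabla v=\int_\Omega fv\qquad\forall v\in H^1(\Omega).
\end{equation}

\begin{proposition}\label{gamma}
As $\delta\to0$, the functionals $J_\delta$ $\Gamma$-converge to $J$ in $L^1(\Omega)$. The functional $J$ has minimizers, and every cluster point of minimizers of $J_\delta$ is one of them.
\end{proposition}

\begin{proof}
Each $\CC_\delta$ is a supremum of continuous functionals, so $J_\delta$ is lower semicontinuous. Exchanging two suprema, we see that $J_\delta$ increases to $J$ as $\delta$ decreases to $0$. This gives the $\Gamma$-convergence \cite[Proposition 5.4]{DM}. The other claims follow from $J(\Omega)<\infty$ and from the compactness of sets with bounded perimeter.
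\end{proof}

\begin{proposition}\label{limit}
Let $E$ be admissible with $\CC(E)<\infty$. Then $\|u_\delta\|_{L^\infty(\Omega)}$ is bounded independently of $\delta$. Along a sequence $\delta\to0$, the fields $\chi_E\nabla u_\delta$ converge strongly in $L^2$ to a flux $\sigma$ for $E$ with $\int_\Omega|\sigma|^2=\CC(E)$.
\end{proposition}

\begin{proof}
We have $\int_\Omega a_\delta|\nabla u_\delta|^2=\CC_\delta(E)\le\CC(E)$. Hence $\delta\nabla u_\delta\to0$ in $L^2$ and, along a sequence, $\chi_E\nabla u_\delta$ converges weakly to some $\sigma$. By \eqref{udelta}, $\sigma$ is a flux for $E$. Then \eqref{dual} gives
\[
\CC(E)\le\int_\Omega|\sigma|^2\le\limsup_{\delta\to0}\int_E|\nabla u_\delta|^2\le\CC(E),
\]
and the convergence is strong.

Cover the support of $f$ with finitely many balls compactly contained in $\Omega_0$, and let $V_1,\dots,V_n$ be the connected components of their union. Since $-\Delta u_\delta=f$ in $\Omega_0$, the energy bound and interior estimates show that the intervals $u_\delta(V_i)$ have uniformly bounded length. Let $(s,t)$ be a bounded interval which lies between the essential infimum and supremum of $u_\delta$ and meets none of them. The function $v=\min\{(u_\delta-s)_+,t-s\}$ is not constant, and on each $V_i$ it equals $0$ or $t-s$. By \eqref{udelta},
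\[
0<\int_\Omega a_\delta|\nabla v|^2=(t-s)\sum_{i\in I}\int_{V_i}f\le\CC(E)
\]
for some set of indices $I$. The sum is positive and can take only finitely many values, so $t-s$ is bounded independently of $\delta$. Therefore the oscillation of $u_\delta$ in $\Omega$ is uniformly bounded.
\end{proof}

\subsection{Main estimates for minimizers}

From now on $E$ is an arbitrary minimizer of $J$, and $\sigma$ is given by Proposition \ref{limit}. Note that $\dv\sigma=0$ in $U$. By \eqref{dual},
\begin{equation}\label{min}
\Per(E)+\lambda|E|+\int|\sigma|^2\le\Per(F)+\lambda|F|+\int|\tau|^2
\end{equation}
for every admissible $F$ and every flux $\tau$ for $F$.

\begin{definition}\label{defout}
A set $F$ is \emph{outward minimizing} in an open set $W$ if
\[
\Per_\lambda(F\cap G;W)\le\Per_\lambda(G;W)\qquad\text{whenever }(G\setminus F)\cap W\Subset W .
\]
\end{definition}

Since $\sigma$ is a flux for every set containing $E$, we have $\Per_\lambda(E;W)\le\Per_\lambda(E\cup G;W)$ for $W\subset U$ and $(G\setminus E)\cap W\Subset W$. Together with the inequality
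\begin{equation}\label{submod}
\Per(E\cap G;W)+\Per(E\cup G;W)\le\Per(E;W)+\Per(G;W),
\end{equation}
this shows that $E$ is outward minimizing in every open $W\subset U$. A countable intersection of outward minimizing sets $F_i$ is again outward minimizing. To see this, apply the definition successively to $G$, $G\cap F_1$, $G\cap F_1\cap F_2,\dots$ and use lower semicontinuity.

We fix an open set $U'\Subset U$ and a radius $r_0$ such that $40r_0<\operatorname{dist}(U',\partial U)$ and $\lambda r_0$ is small. Constants may depend on the data, on $U'$ and on $r_0$, but not on the point or the scale considered.

\begin{lemma}\label{basic}
After a modification on a null set, $E\cap U$ is open and consists exactly of the points of $U$ where $E$ has density one. If $\operatorname{dist}(y,U')<10r_0$ and $r\le10r_0$, then
\begin{gather}
|B_r(y)\setminus E|\ge cr^3\qquad\text{if }y\notin E,\label{dens}\\
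\Per(E;B_r(y))+\int_{B_r(y)}|\sigma|^2\le Cr^2.\label{morrey}
\end{gather}
\end{lemma}

\begin{proof}
All balls are centered at $y$. Suppose that $v(r)=|B_r\setminus E|$ is positive for all $r>0$. Comparing $E$ with $E\cup B_r$ we get $\Per(E;B_r)\le v'(r)+\lambda v(r)$ for a.e.\ $r$. The isoperimetric inequality gives $cv^{2/3}\le2v'+\lambda v$, and the last term can be absorbed because $\lambda r_0$ is small. Integrating, we obtain $v(r)\ge cr^3$. Since $U'$ is arbitrary, a point of $U$ has density one if and only if a ball around it is a.e.\ contained in $E$. This proves the first claim and \eqref{dens}.

Let $\nabla h$ be the orthogonal projection of $\sigma$ onto the gradients in $L^2(B_r;\R^3)$. The function $h$ is harmonic, and the field equal to $\nabla h$ in $B_r$ and to $\sigma$ elsewhere is a flux for $E\cup B_r$. By \eqref{min},
\[
\Per(E;B_r)+\int_{B_r}|\sigma-\nabla h|^2\le4\pi r^2+\lambda|B_r|\le Cr^2 .
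\]
As $|\nabla h|^2$ is subharmonic, $\int_{B_{r/4}}|\sigma|^2\le2\cdot4^{-3}\int_{B_r}|\sigma|^2+Cr^2$. Thus $e(r)=r^{-2}\int_{B_r}|\sigma|^2$ satisfies $e(r/4)\le e(r)/2+C$, and \eqref{morrey} follows by iteration.
\end{proof}

We always use this representative of $E$. The free boundary is then the support of the perimeter measure in $U$.

\begin{proposition}\label{potential}
There is a bounded harmonic function $u$ in $E\cap U$ with $\nabla u=\sigma$, such that
\begin{equation}\label{weak}
\int_E\nabla u\cdot\nabla\big(\zeta\,\Theta(u)\big)=0
\end{equation}
for every Lipschitz $\zeta$ with compact support in $U$ and every Lipschitz $\Theta:\R\to\R$.
\end{proposition}

\begin{proof}
The functions $u_\delta$ are harmonic and uniformly bounded in the open set $E\cap U$. A subsequence converges locally uniformly to a bounded harmonic function $u$, and $\nabla u=\sigma$. Moreover $\zeta\Theta(u_\delta)\rightharpoonup\zeta\Theta(u)$ in $H^1(E\cap U)$. Since $\zeta\Theta(u_\delta)\in H^1(\Omega)$ and $f=0$ in $U$, we have $\int\sigma\cdot\nabla(\zeta\Theta(u_\delta))=0$, and we can pass to the limit.
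\end{proof}

Testing with $\zeta^2(u-k)_+$ gives the Caccioppoli inequality
\begin{equation}\label{cacc}
\int_{E\cap\{u>k\}}\zeta^2|\nabla u|^2\le4\int_E(u-k)_+^2|\nabla\zeta|^2 .
\end{equation}

For $x\in U'$ and $r\le r_0$, the \emph{rescaling at $(x,r)$} is the pair formed by the set $(E-x)/r$ and the function $r^{-1/2}u(x+r\,\cdot)$. It satisfies \eqref{min} with $\lambda r\le1$ in place of $\lambda$. It also satisfies \eqref{weak} and \eqref{cacc} in $B_{10}$, and \eqref{dens} and \eqref{morrey} for balls with center in $B_{10}$ and radius at most $10$. We record a consequence of \eqref{dens}.

\begin{remark}\label{inner}
Let $E_j$ be a sequence of rescaled sets, and let $V\subset B_{10}$ be open with $|V\setminus E_j|\to0$. Then every compact subset of $V$ is contained in $E_j$ for large $j$.
\end{remark}

\begin{remark}\label{wire}
No analogue of \eqref{dens} for the conductor follows from local minimality. Let $\lambda=0$, $E=\{x_1^2+x_2^2<\rho^2\}$ and $u=\rho^{-1/2}x_3$. A compactly supported perturbation of $(E,\sigma)$ carries the same current $\Phi=\pi\rho^{3/2}$ through almost every horizontal plane. A horizontal section of area $a$ therefore contributes at least $\Phi^2/a+2\sqrt{\pi a}$ to the energy. This quantity is minimal at $a=\pi\rho^2$, so the wire is a local minimizer for every $\rho>0$.
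\end{remark}

\section{Regularity of the free boundary}\label{sec:reg}

We will work with two quantities. The first is the normalized oscillation of the potential,
\[
\omega(x,r)=r^{-1/2}\osc_{E\cap Q_r(x)}u,
\]
which we set equal to zero if $E\cap Q_r(x)$ is empty. The second is the perimeter that can be saved by removing material,
\[
\Psi(x,r)=\sup\big\{\Per(E)-\Per(E\setminus A):\ A\Subset Q_r(x)\big\}\le\Per(E;Q_r(x)).
\]
In Subsection \ref{sub:remove} we estimate the cost of a removal. In Subsection \ref{sub:crit} we show that the free boundary is smooth where $\omega$ is small. In Subsection \ref{sub:psi} we bound $\Psi$ at almost every point, and in Subsection \ref{sub:main} we combine these facts.

\subsection{Removing material and rerouting the current}\label{sub:remove}

We first construct a network of wires which collects a given current from the boundary of a cube.

\begin{lemma}\label{tree}
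Let $Q=Q_t$ with $2<t<3$. Let $g\in L^2(\partial Q)$ have zero mean, and set $m=\|g\|_{L^1(\partial Q)}$. There are countably many balls contained in $B_8$, of radii $\rho_i\le2$, and a field $\tau\in L^2(\R^3;\R^3)$ vanishing outside their union, such that $\dv\tau=g\,\HH|_{\partial Q}$ and
\[
\sum_i\rho_i^2\le Cm^{2/3},\qquad\int|\tau|^2\le Cm^{2/3}\big(1+\|g\|_{L^2(\partial Q)}^2\big).
\]
\end{lemma}

\begin{proof}
The only cell of generation $0$ is $\partial Q$, and its center is the origin. The cells of generation $j\ge1$ are obtained by dividing each face into $4^{j-1}$ equal squares. For a cell $S$ of generation $j$, with center $z_S$, put
\[
g_S=\int_Sg,\qquad m_S=\int_S|g|,\qquad\rho_S=\min\{m_S^{2/3},2^{-j}\}.
\]
We discard the cells with $m_S=0$. Write $\beta_\rho=\chi_{B_\rho}/|B_\rho|$ and $\beta_S=\beta_{\rho_S}(\cdot-z_S)$.

Let $j\ge1$ and let $S'$ be the parent of $S$. Then $\rho_S\le\rho_{S'}$, and $d=z_{S'}-z_S$ satisfies $|d|\le C2^{-j}$. The field
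\[
d\int_0^1\beta_{\rho_S}(\cdot-z_S-sd)\,ds
\]
has divergence $\beta_S-\beta_{\rho_S}(\cdot-z_{S'})$ and is bounded by $C\rho_S^{-2}$. It vanishes outside the $\rho_S$-neighborhood $T_S$ of the segment $[z_S,z_{S'}]$. We add to it the radial field with divergence $\beta_{\rho_S}(\cdot-z_{S'})-\beta_{S'}$. The latter vanishes outside $B_{\rho_{S'}}(z_{S'})$ and is bounded by $C\min\{\rho_S^{-2},|\cdot-z_{S'}|^{-2}\}$. The sum $\tau_S$ satisfies
\[
\dv\tau_S=\beta_S-\beta_{S'},\qquad\int|\tau_S|^2\le C2^{-j}\rho_S^{-2}+C\rho_S^{-1}\le C2^{-j}\rho_S^{-2}.
\]

Let $\tau_j=\sum_S g_S\tau_S$, where $S$ runs over generation $j$. There are at most $C4^j$ such cells, so H\"older's inequality gives
\begin{equation}\label{holder}
\sum_S2^{-j}m_S^{2/3}\le C2^{-j/3}m^{2/3}.
\end{equation}
Each $\tau_S$ is supported in $B_{C2^{-j}}(z_S)$, and these balls have bounded overlap. Hence $\int|\tau_j|^2\le C\sum_S2^{-j}m_S^2\rho_S^{-2}$. The terms with $\rho_S=m_S^{2/3}$ are estimated by \eqref{holder}. The other terms occur only if $2^{-j}<m^{2/3}$, and they equal $2^jm_S^2\le C2^{-j}\int_Sg^2$. Therefore
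\[
\sum_{j\ge1}\|\tau_j\|_{L^2}\le Cm^{1/3}+C\|g\|_{L^2}\sum_{2^{-j}<m^{2/3}}2^{-j/2}\le Cm^{1/3}\big(1+\|g\|_{L^2}\big).
\]
Set $\tau=\sum_j\tau_j$. Since $g$ has zero mean, $\dv(\tau_1+\dots+\tau_j)$ is the sum of $g_S\beta_S$ over generation $j$. This converges to $g\,\HH|_{\partial Q}$ in the sense of distributions.

The field $\tau$ vanishes outside the tubes $T_S$ and the ball of generation $0$, whose squared radius is at most $m^{2/3}$. Each $T_S$ is covered by at most $C2^{-j}/\rho_S$ balls of radius $2\rho_S$ centered in $\overline Q$. Summing \eqref{holder} over $j$, we obtain the bound on $\sum\rho_i^2$.
\end{proof}

The next proposition bounds the perimeter that can be saved by removing a part of $E$ in terms of the current that crosses that part.

\begin{proposition}\label{remove}
Consider any rescaling, still denoted by $(E,u)$. Let $w=\zeta\,\Theta(u)$, where $\zeta$ and $\Theta$ are Lipschitz with values in $[0,1]$ and $\zeta=0$ outside $Q_2$. Then for every measurable $A\subset E\cap\{w=1\}$,
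\begin{equation}\label{key}
\Per(E)-\Per(E\setminus A)\le C\Big(\int_E|\nabla u\cdot\nabla w|\Big)^{2/3}.
\end{equation}
\end{proposition}

\begin{proof}
Denote the integral in \eqref{key} by $\Phi$. By \eqref{morrey} and Fubini's theorem we can choose $Q=Q_t$, $2<t<3$, such that $g_0=\sigma\cdot\mathbf n$ satisfies
\[
\|g_0\|_{L^2(\partial Q)}\le C,\qquad\dv(\chi_Q\sigma)=-g_0\,\HH|_{\partial Q}.
\]
By \eqref{weak}, $\dv(w\sigma)=\sigma\cdot\nabla w$, where both products are set to zero outside $E$. Hence the field $N=(1-w)\chi_Q\sigma$ satisfies
\[
\dv N=-g_0\,\HH|_{\partial Q}-\sigma\cdot\nabla w .
\]

Apply Theorem \ref{smirnov} to $N$, and let $N'$ be the integral of $[\gamma]$ over the curves having both ends on $\partial Q$. Then $N'$ is a function with $|N'|\le(1-w)\chi_Q|\sigma|$. Moreover $\dv N'=-g_1\,\HH|_{\partial Q}$, where $g_1^\pm\le g_0^\pm$. Each discarded curve has an end off $\partial Q$, so the discarded curves have $\pi$-measure at most $\Phi$. Each of them has at most one end on $\partial Q$. Thus $g=g_1-g_0$ satisfies
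\[
|g|\le|g_0|,\qquad\|g\|_{L^1(\partial Q)}\le\Phi .
\]
Also $g$ has zero mean, being the divergence of a compactly supported field.

Let $\tau$ be given by Lemma \ref{tree}, and let $G$ be the union of the corresponding balls. By \eqref{morrey},
\[
\Per(G)+|G|+\int_G|\sigma|^2+\int|\tau|^2\le C\sum_i\rho_i^2+\int|\tau|^2\le C\Phi^{2/3}.
\]
The field $\tilde\sigma=(1-\chi_Q)\sigma+N'+\tau$ differs from $\sigma$ by a divergence-free field with compact support in $B_{10}$. It vanishes outside $F=(E\setminus A)\cup G$, so it is a flux for $F$. Since $|\tilde\sigma|\le|\sigma|+|\tau|$,
\[
\int|\tilde\sigma|^2\le\int|\sigma|^2+\int_G|\sigma|^2+2\int|\tau|^2 .
\]
Finally, $\Per(F)\le\Per(E\setminus A)+\Per(G)$ and $|F|\le|E|+|G|$. Inserting these bounds in \eqref{min} gives \eqref{key}.
\end{proof}

\begin{corollary}\label{almost}
For $x\in U'$ and $r\le r_0$ we have $\Psi(x,r)\le Cr^2\omega(x,4r)^{2/3}$. If $E\triangle F\Subset Q_r(x)$, then
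\begin{equation}\label{almostmin}
\Per(E;Q_r(x))\le\Per(F;Q_r(x))+Cr^2\omega(x,4r)^{2/3}+8\lambda r^3 .
\end{equation}
\end{corollary}

\begin{proof}
Rescale at $(x,r)$. By \eqref{cacc}, $\int_{Q_2}|\sigma|^2\le C\omega(x,4r)^2$. The first claim follows from \eqref{key} with $\Theta=1$ and a cutoff $\zeta$ equal to one on $Q_1$. For the second, add the inequalities $\Per(E)\le\Per(E\cap F)+\Psi(x,r)$ and $\Per(E)\le\Per(E\cup F)+8\lambda r^3$, and use \eqref{submod}.
\end{proof}

\subsection{A regularity criterion}\label{sub:crit}

The following proposition turns a bound in measure for the potential into a pointwise bound. It is essential that the constant $M$ may be large.

\begin{proposition}\label{degiorgi}
For every $L>0$ there is $\varepsilon>0$ with the following property. Consider any rescaling $(E,u)$, and let $\Psi_0$ be its value of $\Psi(0,2)$. Let $k\in\R$, $\kappa>0$ and $M\ge0$ satisfy
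\begin{gather*}
u\le k+M\ \text{ in }E\cap Q_2,\qquad\int_{E\cap Q_2}|\nabla u|^2\le L\kappa^2,\\
|E\cap Q_2\cap\{u>k\}|\le\varepsilon,\qquad(1+M^2)\,\Psi_0\le\varepsilon .
\end{gather*}
Then $u\le k+\kappa$ in $E\cap Q_1$. The same statement holds for $-u$.
\end{proposition}

We postpone the proof to the Appendix. The wires of Remark \ref{wire} have $M\sim\rho^{-1/2}$ and $\Psi_0\sim\rho$, which explains the form of the last hypothesis.

\begin{lemma}\label{decay}
There are $\varepsilon_1\in(0,r_0)$ and $\theta_0\in(0,1/2)$ such that, if $x\in U'$, $r\le\varepsilon_1$ and $\omega(x,r)\le\varepsilon_1$, then
\[
\omega(x,\theta r)\le\theta^{1/4}\omega(x,r)\qquad\text{for some }\theta\in[\theta_0,1/2].
\]
\end{lemma}

\begin{proof}
Otherwise there are $x_j\in U'$ and $r_j\to0$ such that $\omega_j=\omega(x_j,r_j)\to0$ and
\begin{equation}\label{contra}
\omega(x_j,\theta r_j)>\theta^{1/4}\omega_j\qquad\forall\theta\in[1/j,1/2].
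\end{equation}
In particular $\omega_j>0$. Let $(E_j,u_j)$ be the rescaling at $(x_j,r_j)$, and set $v_j=(u_j-\inf_{E_j\cap Q_1}u_j)/\omega_j$. Then $0\le v_j\le1$ in $E_j\cap Q_1$, and \eqref{cacc} gives
\begin{equation}\label{vj}
\int_{E_j\cap Q_{1/2}}|\nabla v_j|^2\le C .
\end{equation}

By \eqref{morrey}, up to a subsequence, $E_j\to E_\infty$ in $L^1(Q_{1/4})$. By \eqref{almostmin}, $E_j$ minimizes the perimeter in $Q_{1/4}$ up to an error which tends to zero. Glue a competitor for $E_\infty$ to $E_j$ along the boundary of a slightly smaller cube on which the traces converge. Passing to the limit shows that $E_\infty$ is a local minimizer of the perimeter in $Q_{1/4}$. We may therefore take $E_\infty$ to be an open set with smooth boundary in $Q_{1/4}$.

By Remark \ref{inner}, a subsequence of $v_j$ converges locally uniformly in $E_\infty$ to a harmonic function $v$. By \eqref{vj} and the $L^1$ convergence of the sets, $\chi_{E_j}\nabla v_j\rightharpoonup\chi_{E_\infty}\nabla v$ in $L^2(Q_{1/4})$. The limit field is divergence-free. So $v$ is a weak solution of the homogeneous Neumann problem, and it is smooth up to $\partial E_\infty$ in $Q_{1/4}$. Hence there are $b\in[0,1]$ and $C_*>0$ such that, for all small $s$,
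\[
|v-b|\le C_*s\qquad\text{in }E_\infty\cap Q_s .
\]
This holds trivially if $0\notin\overline{E_\infty}$. Fix $\theta<1/8$ so small that the bound applies with $s=2\theta$ and that $8C_*\theta\le\theta^{3/4}$. Then
\[
\big|E_j\cap Q_{2\theta}\cap\{|v_j-b|>3C_*\theta\}\big|\to0 .
\]

We apply Proposition \ref{degiorgi} to the rescaling at $(x_j,\theta r_j)$. Up to an additive constant, its potential is $M_jv_j(\theta\,\cdot)$, where $M_j=\theta^{-1/2}\omega_j\to0$. Take
\[
k=M_j(b+3C_*\theta),\qquad\kappa=M_jC_*\theta,\qquad M=M_j .
\]
By \eqref{vj} the energy hypothesis holds with $L$ independent of $j$. By Corollary \ref{almost}, $\Psi_0\le C\theta^{-2}\omega_j^{2/3}\to0$. Thus $v_j\le b+4C_*\theta$ in $E_j\cap Q_\theta$ for large $j$, and in the same way $v_j\ge b-4C_*\theta$. It follows that
\[
\omega(x_j,\theta r_j)\le8C_*\theta^{1/2}\omega_j\le\theta^{1/4}\omega_j,
\]
which contradicts \eqref{contra}.
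\end{proof}

We denote by $\mathcal R$ the set of points of $\partial E\cap U$ near which $E$ is, in suitable coordinates, the subgraph of a $C^\infty$ function.

\begin{theorem}\label{criterion}
A point $x\in\partial E\cap U$ belongs to $\mathcal R$ if and only if
\[
\liminf_{r\to0}\omega(x,r)=0 .
\]
The potential is smooth up to $\mathcal R$, and
\begin{equation}\label{EL}
\frac{\partial u}{\partial\mathbf n}=0,\qquad\alpha H+\lambda=|\nabla u|^2\qquad\text{on }\mathcal R,
\end{equation}
where $H$ is the sum of the principal curvatures, positive when $E$ is a ball.
\end{theorem}

\begin{proof}
Assume that the lower limit is zero, and choose $U'$ containing $x$. Take $r\le\varepsilon_1$ with $Q_r(x)\subset U'$ and $\omega(x,r)\le\varepsilon_1/2$. For every $y\in Q_{r/2}(x)$ we have $\omega(y,r/2)\le\varepsilon_1$. Iterating Lemma \ref{decay}, we find
\[
\omega(y,s)\le C(s/r)^{1/4},\qquad0<s\le r/2 .
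\]
By \eqref{almostmin}, Theorem \ref{tamanini} applies in $Q_{r/2}(x)$ with $\gamma=1/12$. Hence $E$ is of class $C^{1,\gamma}$ there. By \eqref{weak} and Schauder theory, $u$ is $C^{1,\gamma}$ up to the boundary and satisfies the Neumann condition.

Let $X$ be a smooth field with compact support in $Q_{r/2}(x)$, and put $\phi_t=\mathrm{id}+tX$. The Piola transform $(D\phi_t\,\sigma/\det D\phi_t)\circ\phi_t^{-1}$ is a flux for $\phi_t(E)$. The derivative of its energy at $t=0$ is
\[
\int_E\big(2\nabla u\otimes\nabla u-|\nabla u|^2I\big):DX=-\int_{\partial E}|\nabla u|^2\,X\cdot\mathbf n,
\]
because the tensor in parentheses is divergence-free in $E$ and continuous up to the boundary. By \eqref{min}, the second equation in \eqref{EL} holds weakly. Now if $\partial E$ is $C^{l,\gamma}$, then $u$ is $C^{l,\gamma}$, so $H$ is $C^{l-1,\gamma}$ and $\partial E$ is $C^{l+1,\gamma}$. Thus $x\in\mathcal R$.

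Conversely, near a point of $\mathcal R$ the function $u$ solves a Neumann problem in a smooth domain, so $\omega(x,r)\le Cr^{1/2}$ for small $r$.
\end{proof}

\subsection{The perimeter saved at a typical point}\label{sub:psi}

In this subsection we use only the outward minimality of $E$. The result is a geometric counterpart of the fact that the Laplacian of a superharmonic function is a measure, and so has finite density almost everywhere.

\begin{proposition}\label{typical}
For $\HH$-almost every $x\in\partial^*E\cap U$,
\[
\liminf_{r\to0}\frac{\Psi(x,r)}{r^3}<\infty .
\]
\end{proposition}

\begin{proof}
\emph{First step.} For a unit vector $e$, let $K_e$ and $\hat K_e$ be the open cones of nonzero vectors which form with $e$ an angle less than $\pi/4$ and $\pi/3$ respectively. For $\rho>0$ set
\[
\Gamma_{e,\rho}=\big\{x\in\partial E:\ B_{2\rho}(x)\Subset U,\ \ x-(\hat K_e\cap B_\rho)\subset E\big\}.
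\]
At a point $x\in\partial^*E\cap U$ the rescaled sets converge to a half-space. By Remark \ref{inner}, $x\in\Gamma_{e,\rho}$ if $e$ is close to the outer normal and $\rho$ is small. So countably many of these sets cover $\partial^*E\cap U$. Fix one of them, call it $\Gamma$, and put $s=\rho/100$. It is enough to prove the claim on the part of $\Gamma$ within distance $s$ from any given point of $\Gamma$. We take this point as the origin and use orthonormal coordinates $y=(y',y_3)$ with $y_3=y\cdot e$. We write $K=K_e$ and $W=B_{\rho/10}$.

\emph{Second step.} We construct an outward minimizing Lipschitz subgraph whose boundary passes through $\Gamma$. Define
\[
F=\big\{y:\ y-(K\cap B_{\rho/2})\subset E\big\}=\bigcap_{v\in K\cap B_{\rho/2}}(E+v).
\]
Let $\tilde F\supset F$ be the intersection over a countable dense set of vectors $v$. By the continuity of translations in $L^1$, $\tilde F$ is a.e.\ contained in $E+v$ for every $v\in K\cap B_{\rho/2}$. By Lemma \ref{basic}, every density point of $\tilde F$ in $B_\rho$ therefore belongs to $F$. Thus $F=\tilde F$ a.e.\ in $B_\rho$. Consequently, for $0<h<s$, the set $F-he$ is outward minimizing in $W$. It is also contained in $E$.

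If $y\in W$, $v\in K$ and $\rho/2\le|v|\le7\rho/10$, the angle between $v$ and $v-y$ is at most $\arcsin(1/5)<\pi/12$. So $v-y\in\hat K_e\cap B_\rho$, and $y-v\in E$ because $0\in\Gamma$. Hence for $y\in F\cap W$ we have $y-(K\cap B_{7\rho/10})\subset E$. As $K$ is a convex cone, this gives
\[
(y-K)\cap W\subset F\qquad\forall y\in F\cap W .
\]
Furthermore, every $x\in\Gamma$ belongs to $F$, while $x+(K\cap B_{\rho/2})$ does not meet $F$, since $x\notin E$. It follows that in the cylinder $\{|y'|<4s,\ |y_3|<8s\}\subset W$ the set $F$ agrees a.e.\ with the subgraph of a $1$-Lipschitz function $\varphi$, whose graph contains $\Gamma\cap B_s$.

\emph{Third step.} Let $r<s/3$, and let $Q_r(x_i)$ be disjoint cubes with $x_i\in\Gamma\cap B_s$. We claim that
\begin{equation}\label{packing}
\sum_i\Psi(x_i,r)\le Cr .
\end{equation}
Put $h=3r$ and
\[
S=\{|y'|<2s,\ |y_3-\varphi(y')|<h\},\qquad F^-=F-he,\qquad F^+=F^-\cup S .
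\]
The layer $S$ is compactly contained in $W$, contains the cubes, and does not meet $F^-$. Its top and bottom have the same area, so
\[
\Per_\lambda(F^+;W)-\Per_\lambda(F^-;W)=8\pi sh+8\pi\lambda s^2h\le Cr .
\]
Given $A_i\Subset Q_r(x_i)$, let $G=E\cap F^+$ and $G'=G\setminus\bigcup_iA_i$. We have $F^+\setminus E\subset S$, $F^-\subset G'$ and $G'\setminus F^-\subset S$. Since both $E$ and $F^-$ are outward minimizing,
\[
\Per_\lambda(G;W)\le\Per_\lambda(F^+;W),\qquad\Per_\lambda(F^-;W)\le\Per_\lambda(G';W).
\]
As $G=E$ in the cubes, we conclude that
\[
\sum_i\big(\Per(E)-\Per(E\setminus A_i)\big)\le\Per_\lambda(G;W)-\Per_\lambda(G';W)\le Cr,
\]
which proves \eqref{packing}.

\emph{Fourth step.} For $\Lambda>0$ and $j\in\mathbb N$, let $Z_{\Lambda,j}$ be the set of $x\in\Gamma\cap B_s$ such that $\Psi(x,r)>\Lambda r^3$ for all $r<1/j$. For small $r$, take a maximal family of disjoint cubes $Q_r(x_i)$ centered in $Z_{\Lambda,j}$. By \eqref{packing} it has at most $C\Lambda^{-1}r^{-2}$ elements, and the cubes $Q_{2r}(x_i)$ cover $Z_{\Lambda,j}$. Letting $r\to0$ we get $\HH(Z_{\Lambda,j})\le C/\Lambda$. The sets $Z_{\Lambda,j}$ increase with $j$, and their union contains all points of $\Gamma\cap B_s$ where $r^{-3}\Psi(x,r)\to\infty$. Since $\Lambda$ is arbitrary, these points form an $\HH$-null set.
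\end{proof}

\subsection{Almost everywhere regularity}\label{sub:main}

We can now prove our main result.

\begin{theorem}\label{main}
Under Assumptions \ref{as:1} and \ref{as:2}, the functional $J$ has minimizers. Every minimizer $E$, after a modification on a null set, has the following properties.
\begin{enumerate}
\item[(i)] The set $E\cap U$ is open and $|\partial E\cap U|=0$.
\item[(ii)] The smooth part $\mathcal R$ of the free boundary is relatively open and dense in $\partial E\cap U$, and
\[
\HH\big((\partial^*E\cap U)\setminus\mathcal R\big)=0 .
\]
In particular $\Per(E;U)=\HH(\mathcal R)$.
\item[(iii)] The potential $u$ is bounded and harmonic in $E\cap U$, is smooth up to $\mathcal R$, and satisfies \eqref{EL}.
\end{enumerate}
\end{theorem}

\begin{proof}
Existence, the openness of $E\cap U$ and (iii) have already been proved.

We prove (ii). Since $|\sigma|^2$ is integrable, $r^{-2}\int_{Q_r(x)}|\sigma|^2\to0$ for $\HH$-almost every $x$ \cite[Section 2.4.3]{EG}. Fix $x\in\partial^*E\cap U$ where this property and the conclusion of Proposition \ref{typical} hold, and choose $U'$ containing $x$. Take $r_j\to0$ with $\Psi(x,2r_j)\le Cr_j^3$, and let $(E_j,u_j)$ be the rescaling at $(x,r_j)$. Denoting by $\Psi_j$ its value of $\Psi(0,2)$, we have
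\begin{equation}\label{small}
\Psi_j\le Cr_j,\qquad\int_{E_j\cap Q_2}|\nabla u_j|^2\to0 .
\end{equation}
The sets $E_j$ converge to a half-space. By Remark \ref{inner} we can apply the Poincar\'e inequality on convex sets which exhaust its intersection with $Q_2$. This gives constants $c_j$ such that
\begin{equation}\label{inmeasure}
\big|E_j\cap Q_2\cap\{|u_j-c_j|>\kappa\}\big|\to0\qquad\forall\kappa>0 .
\end{equation}

We now use the $L^\infty$ bound inherited from the fictitious material. The function $r\mapsto\sup_{E\cap Q_r(x)}u$ is monotone and bounded, so
\[
\eta_j:=\sup_{E\cap Q_{2r_j}(x)}u-\sup_{E\cap Q_{r_j}(x)}u\to0 .
\]
Let $b_j=\sup_{E_j\cap Q_1}u_j$, fix $\kappa\in(0,1)$, and set
\[
k_j=b_j-2\kappa,\qquad M_j=2\kappa+\eta_jr_j^{-1/2}.
\]
Then $u_j\le k_j+M_j$ in $E_j\cap Q_2$, and by \eqref{small}
\[
(1+M_j^2)\,\Psi_j\le C(r_j+\eta_j^2)\to0 .
\]
So, for large $j$, all hypotheses of Proposition \ref{degiorgi} with $L=1$ hold, except possibly the one on the volume. Its conclusion $u_j\le b_j-\kappa$ in $E_j\cap Q_1$ is false by the definition of $b_j$. Therefore
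\begin{equation}\label{fat}
\big|E_j\cap Q_2\cap\{u_j>b_j-2\kappa\}\big|>\varepsilon\qquad\text{for large }j .
\end{equation}
Comparing with \eqref{inmeasure}, we find $b_j\le c_j+3\kappa$ for large $j$. The same argument applies to $-u$, so $\omega(x,r_j)\le6\kappa$ for large $j$. Since $\kappa$ is arbitrary, Theorem \ref{criterion} gives $x\in\mathcal R$.

Thus $\mathcal R$ has full measure in $\partial^*E\cap U$. It is relatively open by definition, and it is dense because $\partial E\cap U$ is the support of the perimeter measure.

It remains to show that $|\partial E\cap U|=0$. At Lebesgue-almost every $x\in U\setminus E$ we have
\[
|E\cap Q_r(x)|+\int_{Q_r(x)}|\sigma|^2+\Per(E;Q_r(x))=o(r^3),
\]
since the perimeter measure is singular. Suppose that such a point lies on $\partial E$. Then \eqref{small} holds along any sequence $r_j\to0$, and $E_j\cap Q_1\ne\emptyset$. These facts were enough to derive \eqref{fat}, which now contradicts $|E_j\cap Q_2|\to0$.
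\end{proof}

\section{Final remarks}\label{sec:final}

We have shown that the perimeter penalization makes the free boundary of an optimal three-dimensional conductor smooth almost everywhere with respect to the perimeter measure. By Proposition \ref{gamma}, this applies in particular to every limit of optimal designs with a vanishing fictitious conductivity.

Theorem \ref{main} is a partial regularity result, whereas the planar theorem of \cite{CL} holds at every point. We do not know whether singular points occur. By Federer's theorem, the set $(\partial E\cap U)\setminus\mathcal R$ consists, up to an $\HH$-null set, of points where $E$ has density zero. We have proved that it is nowhere dense in the free boundary and has zero volume, but not that it is $\HH$-null. This would require excluding an accumulation of ever thinner wires inside the void. For the same reason, we do not claim that the supremum in \eqref{compl} is unchanged if one allows all functions of $H^1(E)$.

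The dimension enters in a critical way. In $\R^n$, a wire of length $r$ and radius $r^2/\eta^2$ has perimeter of order $r^{2n-3}\eta^{4-2n}$, while the bound corresponding to Proposition \ref{typical} is $r^n$. The exponents agree for $n=3$, and the comparison gives nothing for $n\ge4$. Linear elasticity also remains open, since both the truncations and Theorem \ref{smirnov} are specific to scalar problems.

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{degiorgi}]
We split the argument into three steps. Constants may depend on $L$, but not on $k$, $\kappa$ or $M$. The proof for $-u$ is identical.

\emph{First step.} We introduce the level sets. In the open set $E\cap Q_2$ define the locally Lipschitz functions
\[
v=\frac{u-k}{\kappa},\qquad\psi(y)=\min\{v(y),\,2-|y|_\infty\},
\]
where $|y|_\infty=\max_i|y_i|$. For $0\le t\le1$ put
\[
A_t=\{\psi>t\}=E\cap Q_{2-t}\cap\{v>t\},\qquad\ell(t)=\HH(\{\psi=t\}).
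\]
Since $A_1$ is open, it is enough to prove that $|A_1|=0$.

Let $t>0$ and $\ell(t)<\infty$. By Lemma \ref{basic}, the essential boundary of $A_t$ is contained in the union of $\{\psi=t\}$ and the essential boundary of $E$. So $A_t$ has finite perimeter by Federer's criterion \cite[Section 5.11]{EG}. By \cite[Theorem 16.3]{M},
\begin{equation}\label{split}
\Per(A_t)\le\Per(E)-\Per(E\setminus A_t)+2\ell(t)\le\Psi_0+2\ell(t).
\end{equation}
The coarea formula gives
\[
\int_0^{1/4}\ell(t)\,dt\le|A_0|+\int_{A_0}|\nabla v|\le\varepsilon+(L\varepsilon)^{1/2}.
\]
Hence, for $\varepsilon\le1$, there is $s_0\in(0,1/4)$ with
\begin{equation}\label{start}
\Per(A_{s_0})\le C\varepsilon^{1/2}.
\end{equation}

\emph{Second step.} Let $s,h>0$ with $s+4h\le1$, and assume that $p=\Per(A_s)\le1$. We show that there is $t\in(s,s+4h)$ such that
\begin{equation}\label{step}
\Per(A_t)\le\min\big\{\Psi_0,\ Ch^{-2}M^{2/3}p^{4/3}\big\}+Ch^{-2}p^{5/4}.
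\end{equation}

Set $a(r)=\HH(A_s\cap\partial Q_r)$. Slicing $A_s$ by planes parallel to the coordinate planes and using the planar isoperimetric inequality, we get $\int_0^2a(r)^{1/2}dr\le Cp$. So every interval of length $h$ contains a set of radii of measure $h/2$ on which $a(r)\le Ch^{-2}p^2$. For $i=1,2$ we construct a cutoff $\zeta_i$, depending only on $|y|_\infty$, which equals one on $Q_{2-s-ih}$ and vanishes outside $Q_{2-s-(i-1)h}$. We give it slope $-2/h$ on such a set of radii and slope zero elsewhere. Then
\begin{equation}\label{cut}
\int_{A_s}|\nabla\zeta_i|^2\le Ch^{-3}p^2 .
\end{equation}
By \eqref{cacc} and the bound $v\le M/\kappa$,
\[
\int_{A_s}\zeta_1^2|\nabla v|^2\le\min\big\{L,\ C(M/\kappa)^2h^{-3}p^2\big\}.
\]
Since $\zeta_1=1$ on the support of $\zeta_2$, the Cauchy--Schwarz inequality and \eqref{cut} yield
\begin{equation}\label{X}
Y:=\int_{A_s}|\nabla v||\nabla\zeta_2|\le C\min\big\{h^{-3/2}p,\ (M/\kappa)h^{-3}p^2\big\}.
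\end{equation}
Testing \eqref{weak} with $\zeta_2\min\{(v-s)_+,4h\}$, we obtain
\begin{equation}\label{band}
\int_{E\cap\{s<v<s+4h\}}\zeta_2|\nabla v|^2\le4hY .
\end{equation}

The function $w=\zeta_2\min\{(v-s)_+/(2h),1\}$ equals one on $A_{s+2h}$. By \eqref{band} and \eqref{X},
\[
\int_E|\nabla u\cdot\nabla w|\le3\kappa Y\le CMh^{-3}p^2 .
\]
Proposition \ref{remove} then gives, for every $t\in(s+2h,s+4h)$,
\begin{equation}\label{gain}
\Per(E)-\Per(E\setminus A_t)\le Ch^{-2}M^{2/3}p^{4/3}.
\end{equation}
On the other hand, $|A_s|\le Cp^{3/2}$ by the isoperimetric inequality. The coarea formula, \eqref{band} and the first bound in \eqref{X} give
\[
\begin{aligned}
\int_{s+2h}^{s+4h}\ell(t)\,dt&\le|A_s|+\int_{A_{s+2h}\cap\{v<s+4h\}}|\nabla v|\\
&\le|A_s|+|A_s|^{1/2}(4hY)^{1/2}\le Ch^{-1/4}p^{5/4}.
\end{aligned}
\]
So $\ell(t)\le Ch^{-2}p^{5/4}$ for some $t\in(s+2h,s+4h)$. Together with \eqref{split} and \eqref{gain}, this proves \eqref{step}.

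\emph{Third step.} We iterate \eqref{step} twice. We use the following fact, which is proved by induction: if $0\le y_{j+1}\le C4^jy_j^{5/4}$ and $0\le y_0\le(4^4C)^{-4}$, then $y_j\le4^{-4j}y_0$.

Put $\mu=\varepsilon/(1+M^2)$, so that $\Psi_0\le\mu$. Starting from $s_0$, apply \eqref{step} with $h=2^{-j-5}$ at step $j$. We obtain increasing levels $s_j<1/2$ such that $p_j=\Per(A_{s_j})$ satisfies
\[
p_{j+1}\le\mu+C4^jp_j^{5/4}.
\]
We stop as soon as $p_{j+1}\le2\mu$. Until then, $p_{j+1}\le2C4^jp_j^{5/4}$. If $\varepsilon$ is small, \eqref{start} implies that $p_j\le4^{-4j}p_0\le1$ up to that moment. Since $\mu>0$, the process stops after finitely many steps, at a level $t_0<1/2$ with $\Per(A_{t_0})\le2\mu$.

Now restart from $t_0$, again with $h=2^{-j-5}$, and use the second term of the minimum in \eqref{step}. We obtain increasing levels $t_j<3/4$. The numbers $q_j=(1+M^2)\Per(A_{t_j})$ satisfy $q_0\le2\varepsilon$ and, as long as $q_j\le1$,
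\[
q_{j+1}\le C4^j\big(q_j^{4/3}+q_j^{5/4}\big)\le2C4^jq_j^{5/4}.
\]
For $\varepsilon$ small it follows that $q_j\to0$. Hence $|A_1|\le|A_{t_j}|\le Cq_j^{3/2}\to0$, and the proof is complete.
\end{proof}

\end{document}
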